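\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frr{\mathfrak{r}}
\newcommand\frM{\mathfrak{M}}
\newcommand\CC{\mathbb{C}}
\newcommand\one{\mathbf{1}}
\newcommand\ot{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
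\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Geometric origin of logarithmic conformal blocks]{Geometric origin of logarithmic conformal blocks in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conformal blocks of a pivotal finite tensor category whose simple objects are invertible are of geometric origin in every genus: each composition factor of the monodromy occurs in the cohomology of a family of smooth projective varieties. More generally, geometric origin passes from a fusion category to the finite tensor categories built on it by extensions or by screening operators, and from a finite ribbon category to its modular reductions. It follows that the braid group representations of all finite dimensional pointed Hopf algebras are of geometric origin, and so are the projective Reshetikhin--Turaev representations of all simple Lie algebras in all genera. Our starting point is the genus $0$ work of Ramadas and Belkale.
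\end{abstract}

\maketitle

\section{Introduction}

Let $\cC$ be a pivotal finite tensor category over $\CC$, not necessarily semisimple. Let $\Sigma$ be a surface of genus $g$ with $N\geq1$ boundary circles, labelled by projective objects $X=(X_1,\dots,X_N)$. To this data one attaches the string-net space $\cS_\cC(\Sigma;X)$. It is a finite dimensional representation of the mapping class group, hence a local system on a moduli space of curves. By a theorem of M\"uller, Schweigert, Woike and Yang \cite{MSWY}, these are the conformal blocks which Lyubashenko's construction \cite{Ly} attaches to the Drinfeld center $Z(\cC)$. For the category of a simple Lie algebra $\frg$ at level $k$, they contain the local systems $\End(\cV)$, where $\cV$ is a bundle of WZW conformal blocks. For non-semisimple $\cC$ they are the blocks of logarithmic conformal field theory.

Belkale \cite{B}, following Ramadas \cite{R}, explained the unitarity of $\cV$ in genus $0$ by placing $\cV$ in the cohomology of a family of smooth projective varieties. Behind this lies the question whether conformal blocks come from algebraic geometry in general. Godfard \cite{G} has shown that the blocks of every modular fusion category carry variations of Hodge structure. His proof uses Ocneanu rigidity and constructs no varieties. In the logarithmic case Ocneanu rigidity is not available, and unitarity fails in general, since Dehn twists can have Jordan blocks (see \cite{DGGPR}). We show that geometric origin nevertheless holds for a large class of categories.

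Call $\cC$ \emph{geometric} if every composition factor of every $\cS_\cC(\Sigma;X)$ occurs in the cohomology of a smooth projective family over a dense open subset of the moduli space (Definitions \ref{geom} and \ref{geomcat}).

\begin{theorem}\label{main}
Let $\cC$ be a pivotal finite tensor category and $\cA$ a geometric pivotal fusion category. Assume one of the following.
\begin{enumerate}
\item[(a)] The semisimple objects of $\cC$ are closed under tensor products, and $\cA$ is the subcategory which they form.
\item[(b)] $\cC$ is generated over $\cA$ by a screening operator (Definition \ref{screen}).
\end{enumerate}
Then $\cC$ is geometric. In particular, $\cC$ is geometric if its simple objects are invertible.
\end{theorem}

The group of invertible objects may be non-abelian, and the associator is arbitrary. The proof uses no classification results. The next theorem brings us back to semisimple theories.

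\begin{theorem}\label{reduction}
Let $\cT$ be a linear ribbon category with $\End(\one)=\CC$. Suppose that it has a ribbon functor to a geometric finite ribbon category $\cC$, and a full, essentially surjective ribbon functor to a modular fusion category $\cM$. Then $\cM$ is geometric.
\end{theorem}

\begin{corollary}\label{examples}
\begin{enumerate}
\item Let $Z$ be a finite dimensional Yetter--Drinfeld module over a finite dimensional pointed Hopf algebra. For every $d\geq 2$, the representation of the pure braid group on $Z^{\ot d}$ is of geometric origin.
\item Let $\cV$ be the projective Reshetikhin--Turaev representation attached to a simple Lie algebra, a level $k\geq1$, and a surface of any genus marked with weights of level $k$. Then $\End(\cV)$ is of geometric origin.
\end{enumerate}
\end{corollary}

We do not settle the question for arbitrary fusion categories. For example, we say nothing about the Haagerup category. In (2) we treat $\cV$ only as a projective local system, and we do not reprove the positivity of its metric.

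The genus $0$ argument of \cite{R,B} runs as follows.
\begin{enumerate}
\item Lowering currents are inserted at auxiliary points of the curve. This turns a conformal block into a twisted differential form on a configuration space.
\item The form determines the block, as one sees by taking residues.
\item The resulting map to cohomology is flat, by Schechtman--Varchenko \cite{SV}.
\item The form extends to a smooth compactification of a finite cover.
\end{enumerate}

\subsection{The main steps of our proof}
An abstract tensor category has no currents, so we construct cycles instead of forms. A vector of $\cS_\cC(\Sigma;X)$ is represented by a labelled graph on $\Sigma$. We let $m$ auxiliary points run over this graph, and insert a screening operator at each of them. The Leibniz rule for the screening operator says that the resulting chain has no boundary at the vertices (Section \ref{cycle}). The construction commutes with diffeomorphisms, so flatness is automatic in every genus.

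In place of residues, we restrict the cycle to the configurations in which each point is confined to a band across the surface. This recovers the matrix coefficients of all products of screening operators (Section \ref{bands}). The homology group containing the cycle is built from Gauss--Manin systems (Section \ref{gm}).

In case (b) the matrix coefficients determine the block. In case (a) no screening operator is given. We make one out of $\Ext^1$, and it determines the leading term of a block with respect to an invariant filtration (Section \ref{proofmain}). Theorem \ref{reduction} follows by comparing invariants of ribbon graphs in $\mathbb{R}^3$ (Section \ref{wzw}).

\subsection{Earlier work}
Screening contours were related to quantum groups in \cite{SV,FW}, and to Nichols algebras in \cite{ST,Le}. Bezrukavnikov, Finkelberg and Schechtman \cite{BFS} realized small quantum groups by factorizable sheaves, including on curves of higher genus. Nichols algebras were linked with configuration spaces and Hurwitz spaces in \cite{KS,ETW}.

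The closest result in higher genus is that of De Renzi and Martel \cite{DM}. Building on \cite{BPS}, they embed Lyubashenko's representations for small quantum $\mathfrak{sl}_2$ in twisted homology of configuration spaces, by computing both actions on generators. See \cite{BM,An} for further homological constructions. Our cycles extend to arbitrary graphs the cycles of points on an arc used in these papers, which go back to Lawrence and Bigelow. The coefficient system uses Kirillov's marked points \cite{Ki}. Filtering by the radical, as we do in case (a), is a standard device for Hopf algebras and tensor categories \cite{EO}.

\section{Basic definitions in the theory of string-nets}

We use \cite{EGNO} as a reference for tensor categories. All categories and functors are $\CC$-linear. In a finite tensor category, projective objects are injective and their duals are projective.

\subsection{Local systems of geometric origin}

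\begin{definition}\label{geom}
A complex local system on a smooth connected variety is \emph{of geometric origin}, or \emph{geometric}, if each of its composition factors is, on some dense Zariski open set $U$, a subquotient of $R^if_*\CC$ for some $i$ and some smooth projective morphism $f:W\to U$.
\end{definition}

By Deligne's semisimplicity theorem \cite{D}, such a subquotient is a direct summand. Geometric local systems are closed under subquotients and extensions. They include all local systems with finite monodromy.

\begin{lemma}\label{push}
Let $\pi:T\to S$ be a morphism of smooth connected quasi-projective varieties which is a topological fiber bundle. If $\cL$ is geometric on $T$, then each $R^i\pi_*\cL$ is geometric. In particular, if the fibers are connected, a local system on $S$ is geometric as soon as its pull-back is.
\end{lemma}
\begin{proof}
By the long exact sequence we may assume that $\cL$ is irreducible, and is a summand of $R^jf_*\CC$ on a dense open set. Extend $f$ to a projective morphism $h:W\to T$ with $W$ smooth. Up to a shift, $\cL$ is the intermediate extension of its restriction to any dense open set. So the decomposition theorem \cite{BBD} makes $\cL[-j]$ a summand of $Rh_*\CC$. Hence $R^i\pi_*\cL$ is a summand of $R^{i+j}(\pi h)_*\CC$.

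After shrinking $S$, the variety $W$ is the complement of a relative simple normal crossings divisor in a smooth projective $S$-scheme. The weight spectral sequence \cite{D} builds $R^{i+j}(\pi h)_*\CC$ out of subquotients of the cohomology of the closed strata. These are smooth and projective over $S$. The last assertion is the case $i=0$.
\end{proof}

\subsection{Nets}
Throughout, $\Sigma$ is a compact connected oriented surface of genus $g$ with $N\geq1$ boundary circles and $\chi(\Sigma)<0$. Diffeomorphisms are the identity near $\partial\Sigma$, and $\Mod(\Sigma)$ is the group of their isotopy classes. It is the fundamental group of the smooth quasi-projective variety $\frM_\Sigma$ which classifies curves of genus $g$ with $N$ distinct points and a non-zero tangent vector at each. We identify its representations with local systems on $\frM_\Sigma$.

Choose a closed interval $J_l$ in the $l$th boundary circle. Put $J=\bigcup J_l$ and $I=\partial\Sigma-J$.

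Let $\cT$ be a pivotal category and $X=(X_1,\dots,X_N)$ a tuple of objects. A \emph{net} is a finite graph embedded in $\Sigma$, whose oriented edges are labelled by objects and whose vertices (coupons) are labelled by morphisms, as in the planar graphical calculus. It meets $\partial\Sigma$ only at one fixed interior point of each $J_l$, where an outgoing edge labelled $X_l$ ends. We require every closed loop to carry a vertex.

Let $\cN_\cT(\Sigma;X)$ be the vector space with basis the isotopy classes of nets. The string-net space $\cS_\cT(\Sigma;X)$ is its quotient by the linear relations which hold in discs by the graphical calculus. The group $\Mod(\Sigma)$ acts on both spaces.

\begin{definition}\label{geomcat}
A pivotal finite tensor category $\cC$ is \emph{geometric} if $\cS_\cC(\Sigma;X)$ is geometric for all $\Sigma$ and all tuples $X$ of projective objects.
\end{definition}

\subsection{Cutting the surface}\label{cut}
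Choose disjoint co-oriented arcs $\alpha_1,\dots,\alpha_n$, with ends in $I$, which cut $\Sigma$ into a disc $D$. Here $n=2g+N-1$.

For $n$-tuples of objects $M$ and $M'$, let $\Phi(M;M')$ be the tensor product of the objects $X_l$, $M_i$ and $(M_i')^*$ in their order around $\partial D$, beginning with $X_1$. We put $M_i$ on the side of $\alpha_i$ where the co-orientation points out of $D$, and $(M'_i)^*$ on the other side. Thus $\Phi$ is covariant in $M$ and contravariant in $M'$.

A net transverse to the arcs determines objects $M_i$, the tensor products of the labels (or their duals) of the edges crossing $\alpha_i$. Its evaluation in $D$ is a morphism
$$f:\one\to\Phi(M;M).$$
We call $(M,f)$ its \emph{standard form}. It gives the usual gluing formula (see \cite{Ki,MSWY})
\begin{equation}\label{glue}
\cS_\cT(\Sigma;X)=\int^{M}\Hom(\one,\Phi(M;M)).
\end{equation}
Indeed, a local relation can be moved off the arcs. A generic isotopy changes the standard form by moving a coupon, a cup or a cap across an arc, and these are the relations of the coend.

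For a fusion category $\cA$, this becomes a sum over $n$-tuples of simple objects:
\begin{equation}\label{gluefusion}
\cS_\cA(\Sigma;X)=\bigoplus_{b}\Hom(\one,\Phi(b;b)).
\end{equation}
The $b$-component of $(M,f)$ is $\sum_\iota\Phi(\iota^\dagger;\iota)\circ f$. Here each $\iota_i$ runs through a basis of $\Hom(b_i,M_i)$, and $\iota_i^\dagger$ through the dual basis of $\Hom(M_i,b_i)$.

Now let $\cC$ be a pivotal finite tensor category. Identify it, as a linear category, with the finite dimensional modules over a finite dimensional algebra $A$, and put $B=A^{\ot n}$. A tuple $M$ gives the $B$-module $M_1\ot_\CC\dots\ot_\CC M_n$, also written $M$. Since $\Phi$ is exact in each variable, it extends to an exact functor from finite dimensional $B$-bimodules to $\cC$, with $\Phi(M;M')=\Phi(M\ot_\CC {M'}^\vee)$ \cite[\S1.11]{EGNO}. Here $\vee$ is the linear dual. Let
$$\mu:M\ot_\CC M^\vee\to B^\vee,\qquad \mu(v\ot\xi)(x)=\xi(xv),$$
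be the matrix coefficient map. For a net $\nu$ with standard form $(M,f)$, put
$$\hat\nu=\Phi(\mu)\circ f\in\Hom(\one,\Phi(B^\vee)),$$
and extend this linearly.

\begin{lemma}\label{coend}
The maps $\Phi(\mu)$ make $\Phi(B^\vee)$ the coend of $\Phi(M;M)$ in $\cC$. If $X_1$ is projective, then $\nu\mapsto\hat\nu$ induces an isomorphism
$$\cS_\cC(\Sigma;X)\simeq\Hom(\one,\Phi(B^\vee)).$$
\end{lemma}
\begin{proof}
The maps $\mu$ make $B^\vee$ the coend of $M\ot_\CC M^\vee$ in the category of all bimodules. An exact functor between categories of finite dimensional modules over finite dimensional algebras is given by tensoring with a bimodule, so it preserves this coend. Apply this to $\Phi$, and then to $\Hom(\one,\Phi(-))$. The latter functor is exact because $\Hom(\one,X_1\ot-)=\Hom(X_1^*,-)$.
\end{proof}

The same proof works if the $M_i$ are restricted to be projective. So for projective $X$ our spaces agree with those of \cite{MSWY}, where all edges have projective labels.

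\subsection{Pointed fusion categories}

\begin{lemma}\label{pointed}
A pivotal fusion category whose simple objects are invertible is geometric. In fact its representations $\cS_\cA(\Sigma;X)$ have finite image.
\end{lemma}
\begin{proof}
(Compare \cite{Gu}.) The category consists of vector spaces graded by a finite group $G$. Its associator can be taken with values in the $r$th roots of unity, for some multiple $r$ of $|G|$. The pivotal structure differs from the standard one by a character of $G$, so it is also given by $r$th roots of unity.

We may assume that the $X_l$ are simple. Consider the nets whose edges have simple labels and whose coupons are $r$th roots of unity times the canonical isomorphisms. They span $\cS_\cA(\Sigma;X)$ and are permuted by $\Mod(\Sigma)$. Each is an $r$th root of unity times a standard basis vector of \eqref{gluefusion}. So they give a finite invariant spanning set.
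\end{proof}

\section{Formulation of the period theorem}

\subsection{Screening operators}
Let $F:\cT\to\cA$ be a pivotal monoidal functor to a pivotal fusion category. Let $V$ be an object of $Z(\cA)$, with half-braiding $c_a:V\ot a\to a\ot V$. We draw $c$ as a $V$-edge passing over another edge.

\begin{definition}\label{screen}
A \emph{screening operator} is a natural transformation $s_M:V\ot FM\to FM$ which satisfies the Leibniz rule
\begin{equation}\label{leibniz}
s_{M\ot M'}=s_M\ot1+(1\ot s_{M'})\circ(c_{FM}\ot1).
\end{equation}
Suppose that $\cT=\cC$ is a finite tensor category and $F$ is exact. We say that $\cC$ is \emph{generated over $\cA$ by $s$} if every subobject $U\subset FM$ with $s_M(V\ot U)\subset U$ is the image under $F$ of a subobject of $M$.
\end{definition}

\begin{example}\label{hopf}
Let $H$ be a finite dimensional pivotal Hopf algebra. Suppose that it is generated by an abelian group $G$ of group-like elements, containing the pivot, and by eigenvectors $y_i$ for conjugation by $G$ with $\Delta y_i=y_i\ot1+g_i\ot y_i$ and $g_i\in G$. Let $F$ be restriction to $G$. Put $V=\bigoplus\CC y_i$, with $c(y_i\ot v)=g_iv\ot y_i$ and $s(y_i\ot v)=y_iv$. Then the category of $H$-modules is generated over $\Rep G$ by $s$.
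\end{example}

We draw $s_M$ as a vertex at which a $V$-edge joins an $FM$-edge from the left. Let $\theta$ be the automorphism of $V$ given by a curl in which the earlier part of the edge passes over the later part. (There are two such curls, and they are inverse to each other.)

\begin{lemma}\label{turn}
We have $s_\one=0$. The morphism $s_{M^*}$ is minus the diagram obtained by rotating the vertex $s_M$ through a half-turn, in either direction, while its $V$-edge still begins on the left and passes over the strand. Moreover $s_M\circ(\theta\ot1)=s_M$.
\end{lemma}
\begin{proof}
Taking $M=M'=\one$ in \eqref{leibniz} gives $s_\one=0$. By naturality, the two terms of $s_{M^*\ot M}$ therefore cancel after composition with the evaluation $M^*\ot M\to\one$. Bending the $M$-edge back gives the description of $s_{M^*}$ for one direction of rotation. The evaluation $M\ot M^*\to\one$ gives it for the other.

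Hence $s_M$ is unchanged by a full turn. After a full turn the $V$-edge goes once around the vertex. Pulling it over the vertex, by naturality of $c$, leaves the curl $\theta^{\pm1}$.
\end{proof}

The category $Z(\cA)$ is semisimple, and $\theta$ is a scalar on each simple summand of $V$. By the lemma, $s$ vanishes on the summands where this scalar is not $1$. We discard them, and \emph{assume from now on that $\theta=1$}.

\subsection{The local system}\label{local}
Let $z=(z_1,\dots,z_m)$ be distinct interior points of $\Sigma$, each with a tangent direction. Consider $\cA$-nets with boundary labels $FX$ in which, in addition, a $V$-edge begins at each $z_j$ in the given direction. Let $\cL_m(z)$ be their span modulo isotopy, the local relations away from $z$, and the following relation: an edge may be moved across $z_j$, and then passes under the $V$-edge which begins there.

Moving the points and directions by an ambient isotopy defines parallel transport. A full rotation of the direction at $z_j$ winds the $V$-edge around $z_j$, and the last relation turns this into the curl $\theta^{\pm1}=1$. So the directions can be forgotten. We obtain a local system $\cL_m$ on the ordered configuration space $\Conf_m(\Sigma^\circ)$ of the interior, equivariant under diffeomorphisms. It extends uniquely to the manifold with boundary
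$$Y_m=\Conf_m(\Sigma-J).$$
The group $\Mod(\Sigma)$ acts on the Borel--Moore homology
$$\cH_m=H_m^{BM}(Y_m;\cL_m).$$

Choose disjoint paths from $J_1$ to the points $z_j$. Prolong the $V$-edges backwards along these paths, passing over the net. This defines a linear map
\begin{equation}\label{prolong}
\cL_m(z)\to\cS_\cA\bigl(\Sigma;(V^*)^{\ot m}\ot FX_1,FX_2,\dots,FX_N\bigr).
\end{equation}
It respects isotopy and the local relations because $c$ is natural and multiplicative. The two sides of the relation at $z_j$ give the same prolonged net.

\subsection{Words in the screening operator}
For a simple object $a$ of $\cA$, put $\omega_a(M)=\Hom(a,FM)$. Let $\sigma_M:FM\to V^*\ot FM$ be adjoint to $s_M$. For each pair of simple objects choose a basis $\{t\}$ of $\Hom(a,V^*\ot b)$. There are unique natural operators $x_t:\omega_a(M)\to\omega_b(M)$ with
$$\sigma_M\circ\varphi=\sum_{b,t}(1\ot x_t\varphi)\circ t,\qquad \varphi\in\omega_a(M).$$

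A \emph{word of length $k$} is a composable product $x_{t_k}\cdots x_{t_1}$. The words of length $0$ are the identity operators $e_a$ of the $\omega_a$. The composites $\mathbf t=(1\ot\dots\ot1\ot t_k)\circ\dots\circ t_1$ form a basis of $\Hom(a,(V^*)^{\ot k}\ot b)$. Write $x_{\mathbf t}$ for the corresponding word. Then the $k$-fold iterate of $\sigma_M$ satisfies
\begin{equation}\label{iterate}
\sigma^k_M\circ\varphi=\sum_{b,\mathbf t}(1\ot x_{\mathbf t}\varphi)\circ\mathbf t.
\end{equation}

Let $\Phi_\cA$ be the functor of Section \ref{cut} for $\cA$ and the labels $FX$. Let $x=(x_1,\dots,x_n)$ be a tuple of words $x_i:\omega_{a_i}\to\omega_{b_i}$. For a net $\nu$ with standard form $(M,f)$, define the \emph{matrix coefficient}
\begin{equation}\label{coefficient}
\langle\nu,x\rangle=\sum_\varphi\Phi_\cA(\varphi^\dagger;x\varphi)\circ Ff\ \in\ \Hom(\one,\Phi_\cA(a;b)).
\end{equation}
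Here each $\varphi_i$ runs through a basis of $\omega_{a_i}(M_i)$. Since words are natural in $M$, this does not depend on the standard form. Extend it linearly in $\nu$.

\begin{theorem}\label{period}
Let $s$ be a screening operator for $F:\cT\to\cA$, and let $m\geq0$.
\begin{enumerate}
\item There is a $\Mod(\Sigma)$-equivariant linear map $p_m:\cN_\cT(\Sigma;X)\to\cH_m$, which takes a net to a cycle supported on the configurations of points of its graph.
\item If $p_m(\nu)=0$, then $\langle\nu,x\rangle=0$ for all tuples $x$ of words of total length $m$.
\item If $\cA$ is geometric, then $\cH_m$ is geometric.
\end{enumerate}
\end{theorem}

The three parts are proved in the next three sections.

\section{Proof of Theorem \ref{period}(1): a point runs into a vertex}\label{cycle}

Let $\nu$ be a net. Let $\Gamma$ be its graph, with each coupon regarded as a point and with the ends on $J$ removed. Then $\Conf_m(\Gamma)$ is closed in $Y_m$.

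The space $\Conf_m(\Gamma)$ is a finite union of open cells. A cell records which points lie at which vertices, and the order of the remaining points on each open edge. The $m$-cells have no point at a vertex, and the $(m-1)$-cells have exactly one. So $H_m^{BM}(\Conf_m(\Gamma);\cL_m)$ is the kernel of the cellular boundary map between these two kinds of cells. Collisions of points, and points running into $J$, lie outside $Y_m$ and contribute no boundary.

Orient each $m$-cell by the coordinates $z_1,\dots,z_m$, each increasing in the direction of its edge. Give the cell the following flat section of $\cL_m$. Apply $F$ to $\nu$, insert a vertex $s$ at each $z_j$, and let its $V$-edge begin at a point just to the left of $z_j$. Then transport these points back to $z$. Let $p_m(\nu)$ be the sum of all the $m$-cells with these coefficients.

Consider an $(m-1)$-cell on which $z_j$ lies at a vertex, labelled by
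$$h:M_1\ot\dots\ot M_p\to M'_1\ot\dots\ot M'_q.$$
Near a point of this cell, $\Conf_m(\Gamma)$ has one sheet for each half-edge at the vertex. The incoming half-edges contribute to the boundary with the sign $(-1)^{j-1}$, and the outgoing ones with the opposite sign.

To compare their coefficients, transport the $j$th point to the left of the coupon. In doing so its $V$-edge comes to pass over the half-edges which lie to the left of the given one. By \eqref{leibniz}, the incoming terms add up to $Fh\circ s_{M_1\ot\dots\ot M_p}$, and the outgoing terms add up to $s_{M'_1\ot\dots\ot M'_q}\circ(1\ot Fh)$. (An empty sum is $s_\one=0$.) These two morphisms are equal by naturality of $s$. Hence the boundary vanishes.

We push the cycle forward to $Y_m$. The construction commutes with diffeomorphisms, and those isotopic to the identity act trivially on $\cH_m$. So $p_m$ is defined on isotopy classes and is equivariant. \qed

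\section{Proof of Theorem \ref{period}(2): the points cross the cuts}\label{bands}

Write $m=k_1+\dots+k_n$. In $D$, next to the side of $\alpha_i$ which carries $M_i$, choose $k_i$ disjoint thin bands parallel to $\alpha_i$. Number all the bands $O_1,\dots,O_m$. Each is an open subset of $\Sigma-J$ of the form $(0,1)\times[0,1]$, where the second factor runs along the arc and has its ends in $I$. The product $O=\prod O_j$ is open in $Y_m$. Restriction to it gives a map
\begin{equation}\label{restrict}
\cH_m\to H_m^{BM}(O;\cL_m)=\cL_m(z).
\end{equation}
Here we orient the factors $(0,1)$ by the co-orientations of the arcs, and take $z_j$ near the left end of $O_j$.

Let $\nu$ be a net. After an isotopy, it meets a neighborhood of $\alpha_i$ and its bands in parallel transverse segments, which lie to the right of the points $z_j$. Let $(M,f)$ be its standard form.

The restriction of $p_m(\nu)$ to $O$ is a sum of open cubes, one for each choice of a segment in every band. Each cube counts with the product of the signs with which its segments cross. Transport its coefficient to $z$ within the bands. A positive segment labelled $Q$ then contributes $s_Q$. A negative segment contributes $s_{Q^*}$, by Lemma \ref{turn}. In both cases the $V$-edge passes over the segments to the left. By \eqref{leibniz}, the sum over the segments in one band along $\alpha_i$ is $s_{M_i}$. Therefore the image of $p_m(\nu)$ under \eqref{restrict} is the net $F\nu$ with $s_{M_i}$ inserted $k_i$ times in front of $\alpha_i$.

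Now apply \eqref{prolong}, with paths inside $D$. The resulting net has labels $FM_i$ on the arcs, and its evaluation in $D$ is
$$\beta\circ\Phi_\cA(\sigma^{k}_M;1)\circ Ff.$$
Here $\sigma^k_M$ is the tuple $(\sigma^{k_i}_{M_i})$, and
$$\beta:\Phi_\cA\bigl(((V^*)^{\ot k_i}\ot Q_i)_i;Q'\bigr)\to(V^*)^{\ot m}\ot\Phi_\cA(Q;Q')$$
is a composite of half-braidings. It is invertible, natural in $Q$ and $Q'$, and independent of the net.

Take the $b$-component in \eqref{gluefusion} and remove $\beta$. Insert the decomposition $1_{FM_i}=\sum_{a_i,\varphi_i}\varphi_i\varphi_i^\dagger$, and use \eqref{iterate} and \eqref{coefficient}. We get
\begin{equation}\label{answer}
\sum_\iota\Phi_\cA\bigl((1\ot\iota^\dagger)\sigma_M^k;\iota\bigr)\circ Ff
=\sum_{a,\mathbf t}\Phi_\cA(\mathbf t;1)\circ\langle\nu,x_{\mathbf t}\rangle.
\end{equation}
We have applied a fixed linear map to $p_m(\nu)$. So the right hand side computes its value for every $\nu\in\cN_\cT(\Sigma;X)$.

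As $a_i$ and $\mathbf t_i$ vary, the maps $\mathbf t_i$ are the inclusions in a decomposition of $(V^*)^{\ot k_i}\ot b_i$ into simple objects. The sum in \eqref{answer} is therefore direct. If $p_m(\nu)=0$, each $\langle\nu,x_{\mathbf t}\rangle$ vanishes. Since $b$ and $k_1,\dots,k_n$ were arbitrary, this proves (2). \qed

\section{Proof of Theorem \ref{period}(3): passage to Gauss--Manin systems}\label{gm}

Filter $Y_m$ by the closed subsets on which at least $j$ of the points lie in $I$. This filtration is invariant under diffeomorphisms. The components of the configuration spaces of $I$ are open cells, and diffeomorphisms fix them pointwise. So each component of a stratum is the product of such a cell with $\Conf_r(\Sigma^\circ)$, for some $r\leq m$.

By the long exact sequences in Borel--Moore homology and Poincar\'e duality, it suffices to show that the representations
$$H^i(\Conf_r(\Sigma^\circ);\cL')$$
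are geometric. Here $\cL'$ is obtained from $\cL_m$ by fixing $m-r$ of the points in $I$.

Let $\pi:T_r\to\frM_\Sigma$ be the family of configuration spaces of $r$ points on the punctured curves. The fundamental group of $T_r$ is the mapping class group of $\Sigma$ with $r$ ordered marked points. So the equivariant local system $\cL'$ is a local system on $T_r$, and the representation above is the monodromy of $R^i\pi_*\cL'$. By Lemma \ref{push}, it remains to show that $\cL'$ is geometric on $T_r$.

Let $\Sigma_r$ be $\Sigma$ with $r$ discs removed. Then $\frM_{\Sigma_r}\to T_r$ is a $(\CC^*)^r$-bundle. By the definition in Section \ref{local}, the pull-back of $\cL'$ is a quotient of
$$\cS_\cA(\Sigma_r;X'_1,\dots,X'_N,V^*,\dots,V^*).$$
Here $X_l'$ is the tensor product of $FX_l$ with one copy of $V^*$ for each fixed point on the $l$th circle. (Any edge which separates a point close to the boundary from the boundary can be moved across that point.) This string-net space is geometric by hypothesis. Hence so is $\cL'$, by the last assertion of Lemma \ref{push}. \qed

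\section{Proof of Theorem \ref{main}}\label{proofmain}

Fix $\Sigma$ and projective labels $X$. The last assertion of the theorem follows from case (a) and Lemma \ref{pointed}. We begin with case (b).

\subsection{Categories generated by a screening operator}\label{caseb}
The functor $\omega=\bigoplus_a\omega_a$ is exact and faithful. So it identifies $\cC$ with the modules over the finite dimensional algebra $A=\End(\omega)$. Let $A'\subset A$ be the span of the words, which is a unital subalgebra.

The $A'$-submodules of $\omega(M)$ correspond to the subobjects of $FM$ which are stable under $s$. By hypothesis, they are $A$-submodules. Applying this to the subspace $A'$ of the regular module gives $A'=A$. Thus $A$ is spanned by the words of length at most $\ell$, for some $\ell$.

For a $B$-bimodule $K$ there is a natural isomorphism
\begin{equation}\label{FPhi}
F\Phi(K)\simeq\bigoplus_{a,b}\Phi_\cA(a;b)\ot_\CC e_aKe_b,
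\end{equation}
since both sides are exact in $K$ and they agree naturally on external tensor products. For $K=B^\vee$ it identifies $F\hat\nu$ with the linear function $x\mapsto\langle\nu,x\rangle$ on $B$.

Put $p=\bigoplus_{m\leq n\ell}p_m$. If $p(\nu)=0$, then $F\hat\nu=0$ by Theorem \ref{period}(2). Hence $\hat\nu=0$, and $\nu$ vanishes in $\cS_\cC(\Sigma;X)$ by Lemma \ref{coend}. So $\cS_\cC(\Sigma;X)$ is a quotient of the subrepresentation
$$p\bigl(\cN_\cC(\Sigma;X)\bigr)\subset\bigoplus_{m\leq n\ell}\cH_m.$$
It is geometric by Theorem \ref{period}(3).

\subsection{The screening operator of extensions}
We now turn to case (a). Let $P$ be the projective cover of $\one$. Put $E=P/\rad^2P$ and $V=\rad P/\rad^2P$, so that $E$ is an extension of $\one$ by $V$. For semisimple $b$, push-out of $E$ identifies $\Hom(V,b)$ with $\Ext^1(\one,b)$.

If $a$ and $b$ are semisimple, so are $b\ot a^*$ and $a^*\ot b$. By adjunction, the push-outs of $E\ot a$ and of $a\ot E$ therefore give bijections
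\begin{equation}\label{ext}
\Hom(V\ot a,b)\simeq\Ext^1(a,b)\simeq\Hom(a\ot V,b).
\end{equation}
Hence there is a unique isomorphism $c_a:V\ot a\to a\ot V$ which carries the class of $E\ot a$ to that of $a\ot E$. By uniqueness it is natural in $a$, and $c_{a\ot a'}=(1\ot c_{a'})(c_a\ot1)$. This makes $V$ an object of $Z(\cA)$.

Let $\cT$ be the category of objects $M$ of $\cC$ with a finite decreasing filtration $(M^i)_{i\in\mathbb{Z}}$ whose graded pieces are semisimple. Morphisms preserve the filtrations. With the tensor product and dual filtrations, $\cT$ is pivotal, and $F=\gr:\cT\to\cA$ is a pivotal monoidal functor. Let
$$s_M:V\ot\gr^iM\to\gr^{i+1}M$$
correspond under \eqref{ext} to the extension $M^i/M^{i+2}$. It is natural in $M$.

The first two graded pieces of $M^i\ot{M'}^j$ form an extension of $\gr^iM\ot\gr^jM'$ by
$$(\gr^{i+1}M\ot\gr^jM')\oplus(\gr^iM\ot\gr^{j+1}M').$$
Its two components are $(M^i/M^{i+2})\ot\gr^jM'$ and $\gr^iM\ot({M'}^j/{M'}^{j+2})$. Under \eqref{ext} they are the two terms of \eqref{leibniz}. So $s$ is a screening operator.

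Identify $\cC$ with the modules over a basic algebra $A$, with radical $\frr$, and choose $\ell$ with $\frr^{\ell+1}=0$. For $M$ in $\cT$ we have $\frr M^i\subset M^{i+1}$. So $\gr A=\bigoplus\frr^i/\frr^{i+1}$ acts on $\gr M=\bigoplus_a\omega_a(M)$.

The space $e_b(\frr/\frr^2)e_a$ is dual to $\Ext^1(a,b)$, and it acts by pairing with the classes of the extensions $M^i/M^{i+2}$. Thus it acts through fixed linear combinations of the $x_t$. Since $\gr A$ is generated in degrees $0$ and $1$, we conclude:
\begin{equation}\label{words}
\text{\parbox{0.8\textwidth}{each element of $\gr A$ acts as a linear combination, independent of $M$, of words of length at most $\ell$.}}
\end{equation}

\subsection{The filtration on conformal blocks}
Filter each $X_l$ so that $X_l^*$ has its radical filtration, starting in degree $0$. Give $B$ its radical filtration and $B^\vee$ the dual filtration. Then $\mu$ preserves filtrations whenever the $M_i$ lie in $\cT$.

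Let $K$ be a filtered bimodule with semisimple graded pieces. The filtrations on $K$ and on the $X_l$ induce one on $\Phi(K)$. By exactness,
\begin{equation}\label{grPhi}
\gr\Phi(K)=\bigoplus_{a,b}\Phi_\cA(a;b)\ot_\CC e_a(\gr K)e_b,
\end{equation}
and this is semisimple. Using Lemma \ref{coend}, define a finite filtration of $\cS_\cC(\Sigma;X)$ by
$$\cS^j=\Hom\bigl(\one,\Phi(B^\vee)^j\bigr).$$

Let $X(j)$ be $X$ with the filtration of $X_1$ shifted, so that its $i$th step is $X_1^{i+j}$. The standard form of a net in $\cN_\cT(\Sigma;X(j))$ is then a morphism $\one\to\Phi(M;M)^j$.

\begin{lemma}\label{strict}
The image of $\cN_\cT(\Sigma;X(j))$ in $\cS_\cC(\Sigma;X)$ is $\cS^j$. In particular, $\cS^j$ is invariant under $\Mod(\Sigma)$.
\end{lemma}
\begin{proof}
The image lies in $\cS^j$ because $\mu$ preserves filtrations.

For the converse, write $\Phi=X_1\ot\Phi'$. A morphism $\one\to\Phi(K)^j$ is the same as a morphism $X_1^*\to\Phi'(K)$ which raises the filtration by $j$. The source has its radical filtration, and the graded pieces of the target are semisimple. So this condition only says that the image lies in $\Phi'(K)^j$. Thus
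$$\Hom(\one,\Phi(K)^j)=\Hom(X_1^*,\Phi'(K)^j).$$

Take each $M_i$ to be $A$ with its radical filtration. Since $\mu(1\ot\xi)=\xi$, the map $\mu:B\ot_\CC B^\vee\to B^\vee$ is onto on each step of the filtration. The same then holds for $\Phi'(\mu)$. As $X_1^*$ is projective, every element of $\cS^j$ lifts to a morphism $f:\one\to\Phi(M;M)^j$. The net with the single coupon $f$ is the required preimage.
\end{proof}

Let $\nu\in\cN_\cT(\Sigma;X(j))$. By \eqref{grPhi}, the image of $\hat\nu$ in $\Hom(\one,\gr^j\Phi(B^\vee))$ is the function $x\mapsto\langle\nu,x\rangle$ on $\gr B$. Suppose that $p_m(\nu)=0$ for all $m\leq n\ell$. By \eqref{words} and Theorem \ref{period}(2), this function vanishes, so $\hat\nu\in\cS^{j+1}$.

Together with Lemma \ref{strict}, this shows that $\cS^j/\cS^{j+1}$ is a subquotient of $\bigoplus_{m\leq n\ell}\cH_m$. By Theorem \ref{period}(3) each of these graded pieces is geometric. Hence so is $\cS_\cC(\Sigma;X)$. \qed

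\section{Modular reductions and the WZW model}\label{wzw}

\subsection{Proof of Theorem \ref{reduction}}
We use the same letter for an object of $\cT$ and for its images. Any boundary labels in $\cM$ lift to labels $X$ in $\cT$, and the map
$$\cN_\cT(\Sigma;X)\to\cS_\cM(\Sigma;X)$$
is onto. In $\cC$, embed each $X_l$ in a projective object $P_l$. Composing the ends of a net with these embeddings gives an equivariant map $\cN_\cT(\Sigma;X)\to\cS_\cC(\Sigma;P)$. We show that an element $\nu$ of its kernel vanishes in $\cS_\cM(\Sigma;X)$. This makes $\cS_\cM(\Sigma;X)$ a subquotient of $\cS_\cC(\Sigma;P)$, which proves the theorem.

The object $\Phi(B^\vee)$ formed with $X$ embeds in the one formed with $P$. So Lemma \ref{coend} gives $\hat\nu=0$ for the labels $X$.

Embed $\Sigma$ in $\mathbb{R}^3$ as the disc $D$ with $n$ bands. Let $\Gamma$ be a ribbon graph labelled in $\cT$, which is attached to the $N$ ends on $J$ and is otherwise disjoint from $\Sigma$. Joining $\nu$ to $\Gamma$ and evaluating gives a scalar $[\nu,\Gamma]$. It can be computed in $\cC$ or in $\cM$.

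A net with standard form $(M,f)$ contributes $d_M\circ f$ to this scalar. Here $d_M:\Phi(M;M)\to\one$ is the value of the tangle formed by $\Gamma$ and the bands labelled $M_i$. This tangle can be evaluated for all tuples $M$ in $\cC$, and $d_M$ is dinatural, since coupons slide along the bands. By Lemma \ref{coend}, it factors through $\Phi(\mu)$. Hence $[\nu,\Gamma]=0$ for every embedding and every $\Gamma$.

It remains to see that these scalars separate the points of $\cS_\cM(\Sigma;X)$. Let $L=\bigoplus_b b^*\ot b$ be the coend of $\cM$. Use the braiding to bring the two ends of each band together. Then \eqref{gluefusion} becomes
$$\cS_\cM(\Sigma;X)\simeq\Hom(\one,X_1\ot\dots\ot X_N\ot L^{\ot n}).$$
Choose the embedding in which the bands follow this braid and are then closed by unlinked caps. Let $\Gamma$ consist of one coupon, joined to the $N$ ends and to $n$ arcs, of which the $i$th clasps the $i$th cap. With simple labels on the arcs, such graphs span the invariants of $L^{\ot n}\ot(X_1\ot\dots\ot X_N)^*$. They all lift to $\cT$.

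The scalar $[\nu,\Gamma]$ is then given by evaluation on the $X_l$ and by the Hopf pairing $L\ot L\to\one$ on each clasp. The Hopf pairing is non-degenerate because $\cM$ is modular \cite{Sh}. In a semisimple category a non-degenerate pairing of objects remains non-degenerate on invariants. So $\nu$ vanishes in $\cS_\cM(\Sigma;X)$. \qed

\subsection{Proof of Corollary \ref{examples}(2)}
Let $h^\vee$ be the dual Coxeter number of $\frg$, let $\delta\in\{1,2,3\}$ be its lacing number, and put $q=\exp(\pi i/\delta(k+h^\vee))$. Let $\cT$ be the ribbon category of tilting modules over Lusztig's quantum group at $q$. Its quotient by the negligible morphisms is the modular category $\cM$ which defines $\cV$ \cite[\S3.3]{BK}.

Let $\Lambda$ be the weight lattice. Choose $r$ such that $q^{(\lambda,\lambda')}$ depends only on the classes of $\lambda$ and $\lambda'$ in $\Lambda/r\Lambda$. The character group $G$ of $\Lambda/r\Lambda$ acts on all finite dimensional weight modules. It contains the $K_i$ and the pivot $K_{2\rho}$. Let $H$ be the algebra of natural operators on these modules generated by $G$ and the $E_i$, $F_i$. It is the small quantum group \cite{Lu} with an enlarged Cartan part, and is a finite dimensional Hopf algebra.

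The $R$-matrix lies in $H\ot H$. Indeed, its diagonal part lies in $\CC[G]\ot\CC[G]$. The rest is a product, over the positive roots $\alpha$, of sums of multiples of $[j]_\alpha!\,E_\alpha^{(j)}\ot F_\alpha^{(j)}$. The non-zero terms are multiples of $E_\alpha^j\ot F_\alpha^j$. The root vectors lie in $H$, because the quantum factorials which occur in Lusztig's braid automorphisms do not vanish at our $q$.

So the category $\cC$ of $H$-modules is a finite ribbon category, and restriction $\cT\to\cC$ is a ribbon functor. Example \ref{hopf} applies to $H$, with the generators $E_i$ and $F_iK_i$. By Lemma \ref{pointed} and Theorem \ref{main}(b), $\cC$ is geometric. By Theorem \ref{reduction}, so is $\cM$.

Finally, $Z(\cM)\simeq\cM\boxtimes\cM^{\mathrm{rev}}$, and the object induced from $\one$ is $\bigoplus_\lambda\lambda\boxtimes\lambda^*$ \cite{EGNO}. The comparison theorem recalled in Section \ref{blocks} therefore gives
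$$\cS_\cM(\Sigma;\one,\dots,\one)\simeq\bigoplus_{\vec\lambda}\End(\cV_{\vec\lambda}).$$
Closed surfaces are covered by adding a point of weight $0$. \qed

\begin{remark}
The Kazhdan--Lusztig--Finkelberg equivalence \cite{F}, which omits a few small levels, identifies $\cM$ with the category of integrable modules of level $k$. Wherever it applies, $\cV$ is the monodromy of the KZ/Hitchin connection (see \cite{BK}).
\end{remark}

\section{Moduli spaces, Hermitian forms and braid groups}

\subsection{Arbitrary labels and closed curves}\label{blocks}
The main theorem of \cite{MSWY} states that the string-net modular functor of $\cC$ is equivalent to Lyubashenko's modular functor of $Z(\cC)$, suitably generalized if $\cC$ is not spherical. The space $\cS_\cC(\Sigma;X)$ is the block whose labels are the images of the $X_l$ under the left adjoint of the forgetful functor $Z(\cC)\to\cC$.

Every object of $Z(\cC)$ is a quotient of such an image, and in the conventions of \cite{MSWY} the blocks are right exact in each label. So if $\cC$ is geometric, the blocks of $Z(\cC)$ with arbitrary labels are geometric.

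The block of a closed surface pulls back to the block of a surface with one boundary circle labelled $\one$. By the last assertion of Lemma \ref{push}, it is geometric on the moduli space of curves with a level structure. The same argument removes the tangent vectors whenever the boundary twists act trivially, as they do on $\End(\cV)$.

\subsection{The flat Hermitian form}
The following takes the place of the unitary metric of \cite{R,B}.

\begin{proposition}
Let $\cL$ be a composition factor of a conformal block of a geometric category. The traces of its monodromy are algebraic integers. On a dense open set, $\cL$ is a complex sub-variation of Hodge structure in the primitive cohomology of a smooth projective family. The Hodge--Riemann form restricts to a flat non-degenerate Hermitian form on $\cL$.
\end{proposition}
\begin{proof}
The eigenvalues of the monodromy are among those of integer matrices. By the Lefschetz decomposition, $\cL$ occurs in primitive cohomology. By \cite[1.13]{D2}, its isotypic component is the tensor product of a complex variation of Hodge structure on $\cL$ with a constant complex Hodge structure. A homogeneous line in the second factor gives the required embedding. A polarization is non-degenerate on any sub-variation.
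\end{proof}

The form need not be definite. On an irreducible summand of $\End(\cV)$ it is, by Schur's lemma, a real multiple of the metric induced by the Kirillov--Wenzl metric on $\cV$ (see \cite{B}).

\subsection{Proof of Corollary \ref{examples}(1)}
By duality, the braided vector space $Z$ is a Yetter--Drinfeld module over a finite dimensional Hopf algebra $K$ whose simple modules are one dimensional. By Radford's theorem, the square $S^2$ of the antipode of $K$ has some finite order $r$.

Let $\widetilde K=K\rtimes\mathbb{Z}/r$, where a group-like generator acts by $S^2$. This Hopf algebra is pivotal. Its simple modules are again one dimensional, since $S^2$ is trivial on the commutative Hopf algebra $K/\rad K$. So its category of modules $\cC$ is geometric, by Theorem \ref{main}. The sum $\widetilde Z$ of the $r$ twists of $Z$ by the powers of $S^2$ is a Yetter--Drinfeld module over $\widetilde K$. It contains $Z$ as a braided subspace.

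Let $\Sigma$ be a disc with $d$ holes. Let $P$ be the regular module, and let $Q\to\widetilde Z$ be a surjection from a projective module. Compose the ends of a net at the holes with this surjection, and prolong them to the outer boundary over the net. This gives a map
$$\cS_\cC(\Sigma;P^*,Q,\dots,Q)\to\Hom_\cC(P,\widetilde Z^{\ot d})=\widetilde Z^{\ot d}.$$
It is equivariant for $\Mod(\Sigma)$, which is the framed pure braid group. It is onto because $P$ is projective. So $\widetilde Z^{\ot d}$ is geometric on
$$\frM_\Sigma=\bigl(\Conf_d(\CC)/\text{translations}\bigr)\times(\CC^*)^d.$$
Restrict it to a slice on which the second coordinate is constant and general. This shows that the pure braid group representation on $\widetilde Z^{\ot d}$, and hence on $Z^{\ot d}$, is geometric. \qed

\end{document}
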